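\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Vortex reconnection in the vanishing viscosity limit}
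\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that vortex reconnection in the 3D Navier--Stokes equations can survive the vanishing viscosity limit. We construct a single smooth initial datum for which, at every small enough viscosity, vortex tubes of arbitrary knot and link types are created and destroyed at prescribed times. The circulation and the volume of these tubes are bounded below independently of the viscosity, so their Reynolds number tends to infinity. We also show, both on the torus and in the whole space, that a trefoil vortex tube can turn into an unknotted ring that carries almost all of its flux, again at a time independent of the viscosity. No force and no singularity of the Euler equations is involved. The mechanism is a resonance between the viscous term and a family of closed vortex lines.
\end{abstract}
\maketitle

\section{Introduction}

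In an ideal fluid, vortices cannot change their topology. To be precise, consider the Navier--Stokes equations
\begin{equation}\label{NS}
\pd_t u+(u\cdot\nabla)u-\nu\Delta u=-\nabla P\,,\qquad \Div u=0\,,\qquad u(\cdot,0)=u_0\,,
\end{equation}
on $M=\TT^3$, where $\TT:=\RR/2\pi\ZZ$, or on $M=\RR^3$. When $\nu=0$ these are the Euler equations, and the vorticity $\om:=\curl u$ of a smooth solution is the push-forward of its initial value by the fluid flow~$\phi_t$. Hence $\phi_t$ maps vortex lines to vortex lines and vortex tubes to vortex tubes. Here a \emph{vortex line} is an integral curve of $\om(\cdot,t)$ for fixed~$t$, and a \emph{vortex tube} is a compact solid torus with $C^1$ boundary that is a union of vortex lines. The \emph{circulation} of a tube is the flux of~$\om$ through a meridian disk, and its knot type is that of its core.

For $\nu>0$ the topology of these structures can change, which is known as vortex reconnection~\cite{KT}. The regime of physical interest is that of large Reynolds number, meaning that the circulation of the tubes is much larger than~$\nu$. This is the regime in which Kleckner and Irvine~\cite{KI} observed that vortex knots untie. In Kerr's simulations of a trefoil~\cite{Kerr}, reconnection takes place on a time scale that is essentially independent of the viscosity.

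The first rigorous examples of reconnection are due to Enciso, Luc\`a and Peralta-Salas~\cite{ELP}. For each fixed $\nu>0$ they constructed solutions on~$\TT^3$ that have contractible vortex tubes of arbitrary topology at some prescribed times and no contractible vortex structures at others. Ciampa and Luc\`a~\cite{CL1} later obtained reconnection on~$\RR^3$ by counting zeros of the vorticity. In both constructions the change of topology comes from the decay of high frequencies under the heat equation. It therefore occurs on the viscous time scale, and the datum must depend on~$\nu$ if the time is prescribed. As is pointed out in~\cite{ELP}, the frequencies needed there are much larger than~$\nu^{-1/2}$, which rules out a passage to the limit $\nu\to0$. For magnetic fields there are analogous examples~\cite{CCL}, as well as examples in which enhanced dissipation makes the reconnection time shorter than the resistive one~\cite{CL2}.

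There is a basic obstacle to reconnection at times independent of~$\nu$. As long as the Euler solution with datum~$u_0$ is smooth, the Navier--Stokes solution is within $O(\nu)$ of it in every Sobolev norm~\cite{Kato,Constantin}. A structure of the initial vorticity that withstands perturbations of some fixed size is therefore preserved when $\nu$ is small. For this reason, reconnection at infinite Reynolds number is usually discussed together with the formation of singularities (see e.g.~\cite{MK}).

Our goal in this paper is to show that a change of topology requires no singularity. The first result says that the creation and destruction of knotted tubes found in~\cite{ELP} can take place for all small viscosities at once, with one initial datum and with tubes that neither shrink nor weaken as $\nu\to0$. We call a closed curve or a tube \emph{contractible} if it is null-homotopic in~$\TT^3$.

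\begin{theorem}\label{T1}
Let $T>0$, let $I_1,\dots,I_n\subset[0,T]$ be compact sets, and let $J\subset(0,T]$ be a compact set disjoint from them. Let $L_1,\dots,L_n$ be any links contained in a ball of~$\TT^3$. Then there are a divergence-free field $u_0\in C^\infty(\TT^3)$ of zero mean, positive constants $\nu_0,c$ and an integer~$m_0$ such that, for every $\nu\in(0,\nu_0]$, the solution of~\eqref{NS} is smooth on $[0,T]$ and has the following properties:
\begin{enumerate}
\item At each time $t\in I_k$ it has a collection of disjoint vortex tubes whose cores form a link isotopic to~$L_k$. Each of these tubes has circulation and volume at least~$c$.
\item At each time $t\in J$ it has no contractible closed vortex lines and no contractible vortex tubes.
\item The scenario is structurally stable: for $t>0$, the assertions about time~$t$ remain true for any smooth divergence-free datum $u_0+w$ with $\|w\|_{H^{m_0}}\leq c\,\nu t$.
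\end{enumerate}
\end{theorem}

\begin{remark}
To picture the result, fix times $0<T_1<\dots<T_{2n}<T$ and a small $\de>0$. Take $I_k:=[T_{2k-1},T_{2k}]$, and let $J$ consist of the times in $[\de,T]$ at distance at least~$\de$ from all these intervals. Then tubes of type~$L_k$ appear within time~$\de$ of~$T_{2k-1}$ and disappear within time~$\de$ of~$T_{2k}$, however small the viscosity is. No homeomorphism of~$\TT^3$ maps them to vortex tubes present at a time in~$J$. Their Reynolds number is at least~$c/\nu$.
\end{remark}

The second result shows that a tube can change its knot type and keep almost all of its flux, and it also holds in the whole space. Let $N$ be a vortex tube of the initial datum and let $\Sigma$ be a meridian disk of~$N$ transverse to the vorticity. Denote by $N_t$ and~$\Sigma_t$ their images under the flow of the viscous fluid. The \emph{share} of a vortex tube $V\subset N_t$ is the flux of $\om(\cdot,t)$ through $V\cap\Sigma_t$ divided by its flux through~$\Sigma_t$. Recall that a \emph{cable} of a knot~$K$ is a knot on the boundary of a tubular neighborhood of~$K$ that winds $q\geq2$ times along~$K$.

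\begin{theorem}\label{T2}
Let $M$ be $\TT^3$ or~$\RR^3$, let $K$ be a knot contained in a ball and let $K'$ be a cable of~$K$. Let $I,I'\subset(0,T]$ be disjoint compact sets and $\de\in(0,\frac12)$. Then there are a smooth divergence-free field~$u_0$ with finite energy and compactly supported vorticity, a pair $(N,\Sigma)$ as above, and $\nu_0>0$ such that, for every $\nu\in(0,\nu_0]$, the solution of~\eqref{NS} is smooth on $[0,T]$ and:
\begin{enumerate}
\item For $t\in I$, the region $N_t$ contains a vortex tube of type~$K$ with share larger than $1-\de$, and every vortex tube in~$N_t$ with share at least~$\de$ is of type~$K$.
\item For $t\in I'$, the same is true with $K'$ in place of~$K$.
\end{enumerate}
As $\nu\to0$, the flux through~$\Sigma_t$ tends to the (nonzero) circulation of~$N$.
\end{theorem}

\begin{remark}
The trefoil is a cable of the unknot. Thus a trefoil vortex tube can untie into a ring, and tie itself again, any finite number of times and at arbitrarily high Reynolds number.
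\end{remark}

Let us describe the ideas behind the proofs. Suppose that the initial vorticity has a tube in which \emph{all} the vortex lines are closed, and label them by a point~$y$ in a disk. By time~$t$, viscosity has changed the circulation of~$u$ along the material loop with label~$y$ by an amount proportional to $\nu t\,H_t(y)$, up to higher order terms. The function~$H_t$ is determined by the Euler solution, and we call it the \emph{viscous Hamiltonian}. The vortex lines at time~$t$ no longer close up, but drift along the level curves of~$H_t$. The drift is slow, but the topology of a vortex line depends on its whole length, so the factor~$\nu$ is irrelevant. Closed level curves give rise to vortex tubes of size independent of~$\nu$, by KAM theory. Level curves that cross the disk let the vortex lines escape.

Two difficulties remain. The first is to control~$H_t$, which is a nonlinear and nonlocal functional of the datum. We prove that, up to a constant factor and a small error, it can be \emph{any} function of $t$ and~$y$ (Theorem~\ref{T.control}). To this end we place the tube in the irrotational part of a steady flow and coil short pieces of it into fine helices. Each helix contributes to~$H_t$ according to its handedness and to the strain that it experiences, and the available strain histories span a dense subspace of $C([0,T])$. The second difficulty is to exclude every contractible structure, no matter how thin, in a field that is $O(\nu)$-close to one with open sets of closed knotted lines. For this we construct a multivalued Lyapunov function whose derivative along the initial vorticity vanishes only on the tubes and at finitely many points. Viscosity makes it strictly increasing on the tubes.

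Several ingredients have precedents. The use of contractibility, and of invariant tori that confine the vortex lines to slabs of~$\TT^3$, comes from~\cite{ELP}. KAM theory with small twist was applied to vortex tubes in~\cite{Acta}. It is known in the physics literature that reconnection is governed by the integral of the non-ideal term along field lines, and that this has a Hamiltonian interpretation~\cite{HS,Greene,YH}. The helices are in the spirit of Nash's spirals~\cite{Nash}. The Lyapunov function combines an argument of Calabi~\cite{Calabi} with the idea of a plug~\cite{Wilson}.

The plan of the paper is the following. In Section~\ref{S.resonant} we define the viscous Hamiltonian and show that its closed level curves produce vortex tubes. In Section~\ref{S.control} we prove that it can be prescribed. Theorem~\ref{T1} is proved, in three steps, in Section~\ref{S.creation}, and Theorem~\ref{T2} in Section~\ref{S.untying}. Section~\ref{S.conclusions} discusses the scope and the limitations of the mechanism.

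\section{Resonant vortex tubes and their viscous Hamiltonian}\label{S.resonant}

We identify a divergence-free field~$\om$ with the closed 2-form $\si:=i_\om(dx_1\wedge dx_2\wedge dx_3)$, and speak of the vortex lines and tubes of~$\si$. The vortex lines are tangent to the kernel of~$\si$. Hence any diffeomorphism~$\Psi$, whether or not it preserves volume, maps the vortex lines and tubes of~$\si$ to those of~$\Psi_*\si$. Every exact 2-form on~$\TT^3$ is the vorticity of a unique divergence-free field of zero mean. On~$\RR^3$, a \emph{smooth} datum or solution will be one whose Sobolev norms~$H^m$ are all finite. By the Biot--Savart law, every compactly supported closed 2-form is the vorticity of such a datum. We write $v^\flat$ for the 1-form dual to a vector field~$v$.

Let $u$ be a smooth solution of the Euler equations on $[0,T]$, with datum~$u_0$, flow~$\phi_t$ and initial vorticity form~$\si_0$. We will use the following classical fact~\cite{Kato,Constantin}, which follows from the $H^m$ energy estimate for the difference of two solutions. Let $m\geq3$, $\nu\geq0$, and let $w$ be smooth and divergence-free. If $\nu+\|w\|_{H^m}$ is small enough, the solution $u^\nu$ of~\eqref{NS} with datum $u_0+w$ is smooth on $[0,T]$ and
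\begin{equation}\label{stab}
\sup_{0\leq t\leq T}\|u^\nu-u\|_{H^m}\leq C\,(\nu+\|w\|_{H^m})\,,
\end{equation}
where $C$ depends only on $u$, $T$ and~$m$. We denote by $\phi^\nu_t$ and~$\si^\nu_t$ the flow and the vorticity form of~$u^\nu$, and set
\begin{equation}\label{beta}
\be_t:=-\frac1t\int_0^t\phi_\tau^*\big(\curl\om(\cdot,\tau)\big)^\flat\,d\tau\,.
\end{equation}
This 1-form depends only on the Euler solution, and it is a continuous function of $t\in[0,T]$ with values in~$C^m$ for every~$m$.

\begin{lemma}\label{L.pullback}
For any~$m$, if $\nu+\|w\|_{H^{m+4}}$ is small enough, then for all $t\in(0,T]$
\begin{equation}\label{pullback}
(\phi^\nu_t)^*\si^\nu_t=\si_0+dw^\flat+\nu t\,d\be^\nu_t\,,\qquad \|\be^\nu_t-\be_t\|_{C^m}\leq C\,(\nu+\|w\|_{H^{m+4}})\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Delta u^\nu=-\curl\om^\nu$, the vorticity equation can be written with a Lie derivative as $(\pd_t+\mathcal L_{u^\nu})\si^\nu_t=-\nu\,d(\curl\om^\nu)^\flat$. Integrating along the flow gives the identity, where $\be^\nu_t$ is defined by~\eqref{beta} with $\phi^\nu$ and $\om^\nu$ in place of $\phi$ and~$\om$. By~\eqref{stab} and the Sobolev embedding, $u^\nu-u$ is bounded by $C(\nu+\|w\|_{H^{m+4}})$ in~$C^{m+2}$. The same bound then holds for the difference of the flows in~$C^{m+1}$, and the estimate follows.
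\end{proof}

We now introduce the tubes on which the small term in~\eqref{pullback} has a large effect. Let $D\subset\RR^2$ be the closed unit disk and let $R$ be the rotation of angle $2\pi p/q$, where $p$ and $q\geq1$ are coprime. Consider the solid torus
\[
\cN:=(D\times\RR)\big/\big((y,s+1)\sim(Ry,s)\big)\,,
\]
oriented by $dy_1\wedge dy_2\wedge ds$. The vortex lines of the form $dy_1\wedge dy_2$ are the closed curves $\{y=\text{const}\}$. If $q=1$ they are parallel copies of the core $\{y=0\}$, and if $q\geq2$ those with $y\neq0$ are cables of the core. Only the case $q=1$ is needed for Theorem~\ref{T1}. Given a 1-form $\be=\be_1dy_1+\be_2dy_2+\be_3ds$ on~$\cN$, we define an $R$-invariant function on~$D$ by
\begin{equation}\label{average}
\lan\be\ran(y):=\frac1q\int_0^q\be_3(y,s)\,ds=\frac1q\sum_{k=0}^{q-1}\int_0^1\be_3(R^ky,s)\,ds\,.
\end{equation}

A \emph{resonant tube} of a closed 2-form~$\si$ is an orientation-preserving embedding $\Theta:\cN\to M$ such that $\Theta^*\si=\kappa\,dy_1\wedge dy_2$ for a constant $\kappa>0$, which we call its \emph{strength}. The \emph{viscous Hamiltonian} of a resonant tube of~$\si_0$ is
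\[
H_t:=\kappa^{-1}\lan\Theta^*\be_t\ran\,.
\]

To pass from level curves of~$H_t$ to vortex tubes we use Moser's small twist theorem~\cite[Theorems 1 and~3]{Moser}. A map of an annulus has the \emph{intersection property} if every closed graph over the angular variable meets its image.

\begin{theorem}[Moser]\label{T.Moser}
Let $\varpi\in C^\infty([a,b])$ have nowhere vanishing derivative, and let $r\geq1$ and $\de>0$. There are an integer~$l$ and $\eta>0$ such that the following holds for all $\ga\in(0,1]$. Any smooth map on $\TT\times[a,b]$ of the form
\[
(\theta,A)\mapsto\big(\theta+\ga\,[\varpi(A)+f_1(\theta,A)],\ A+\ga\,f_2(\theta,A)\big)\,,\qquad \|f_1\|_{C^l}+\|f_2\|_{C^l}<\eta\,,
\]
with the intersection property has an invariant $C^r$ curve on which it is conjugate to an irrational rotation. This curve is $\de$-close in~$C^r$ to a circle $\{A=\mathrm{const}\}$.
\end{theorem}

The return map of an exact form $\si=d\al$ to a transverse annulus has the intersection property. Indeed, the vortex lines joining a closed graph to its image sweep out a surface on which $\si$ vanishes, so $\al$ has the same integral over both curves. If they were disjoint, they would bound a region of the annulus with zero flux, which contradicts transversality.

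Let $G\in C^\infty(D)$ be $R$-invariant. We say that a Jordan curve $\Gamma$ in the interior of~$D$ is a \emph{twisting curve} of~$G$ if it is a periodic orbit of the field $\nabla^\perp G:=(\pd_2G,-\pd_1G)$, and the derivative of the period with respect to~$G$ does not vanish at~$\Gamma$. The curves $R^k\Gamma$ are components of one level set and enclose the same area, so any two of them either coincide or bound disjoint disks. If $\Gamma$ encloses the origin, they all coincide. Otherwise they are distinct for $0\leq k<q$, because a nontrivial rotation cannot preserve a closed disk that misses the origin. In both cases, the curves $\{y=\text{const}\}$ through the disk bounded by~$\Gamma$ fill a solid torus~$\cN_\Gamma$. It is isotopic to a neighborhood of the core in the first case, and to a neighborhood of a curve $\{y=\text{const}\neq0\}$ in the second.

\begin{lemma}\label{L.tubes}
Let $\Gamma$ be a twisting curve of~$G$ and let $\de>0$. There are an integer~$m$ and $\eta>0$ with the following property. For any $C_0$ there is $\ga_0>0$ such that, if
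\[
\|\lan\be\ran-G\|_{C^m(D)}<\eta\,,\qquad \|\be\|_{C^{m+1}(\cN)}\leq C_0\,,\qquad 0<\ga<\ga_0\,,
\]
then $dy_1\wedge dy_2+\ga\,d\be$ has a vortex tube whose boundary is $\de$-close to~$\pd\cN_\Gamma$ in~$C^1$. Every vortex line on this boundary is dense in it.
\end{lemma}

\begin{proof}
With $s$ as the parameter, the vortex lines solve
\[
\frac{dy}{ds}=\ga\,\frac{(\pd_2\be_3-\pd_s\be_2,\ \pd_s\be_1-\pd_1\be_3)}{1+\ga\,(\pd_1\be_2-\pd_2\be_1)}\,.
\]
For small~$\ga$, the return map~$\Pi$ to $\{s=0\}$ is defined on any fixed compact subset of the interior of~$D$, and $\Pi=R+O(\ga)$. We integrate over $0\leq s\leq q$. The terms with~$\pd_s$ drop out by periodicity, so
\[
\Pi^q(y)=y+q\ga\,\nabla^\perp\lan\be\ran(y)+O(\ga^2)\qquad\text{in }C^{m-1}\,,
\]
with constants that depend on~$C_0$. In action-angle coordinates for~$G$ on a thin annulus around~$\Gamma$, this map has the form considered in Theorem~\ref{T.Moser}, with $q\ga$ in place of~$\ga$. The function~$\varpi$ is the frequency of~$\nabla^\perp G$, and
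\[
\|f_1\|_{C^{m-1}}+\|f_2\|_{C^{m-1}}\leq C\eta+O(\ga)\,,
\]
where $C$ does not depend on~$C_0$. We take $m=l+1$, then $\eta$ small, and finally $\ga_0$ small. This yields a $\Pi^q$-invariant curve~$\Gamma'$, as close to~$\Gamma$ in~$C^1$ as we wish, in which every orbit is dense.

If the curves $R^k\Gamma$, $0\leq k<q$, are disjoint, so are the curves $\Pi^k\Gamma'$. If $R\Gamma=\Gamma$, then $\Pi\Gamma'$ meets~$\Gamma'$ by the intersection property. Both curves are minimal sets of~$\Pi^q$, so $\Pi\Gamma'=\Gamma'$. In either case the vortex lines through~$\Gamma'$ form an embedded torus close to~$\pd\cN_\Gamma$, and each of them is dense in it.
\end{proof}

Since $r$ is arbitrary in Theorem~\ref{T.Moser}, the tubes that we construct can be taken of class~$C^r$ for any prescribed~$r$.

\section{A realization result for the Euler equations}\label{S.control}

In this section we show that the viscous Hamiltonian can be prescribed without changing the topology of the initial vorticity. The strain will be supplied by a steady cellular flow that is irrotational near the walls of its cells.

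\begin{lemma}\label{L.background}
There is a smooth steady Euler flow $U=(\pd_2\psi,-\pd_1\psi,0)$ on~$\TT^3$, where $\psi(x_1,x_2)$ is odd in each variable and positive in~$(0,\pi)^2$, such that:
\begin{enumerate}
\item $\curl U=\Omega\,e_3$, where $\Omega\psi\geq0$, and $\Omega=0$ on $\{|\psi|\leq1\}$.
\item Let $\bar g_t$ be the pullback of the Euclidean metric by the flow of~$U$. As $x$ ranges over the plane $\{x_2=0\}$, the functions
\[
E_x(t):=|dx_2|^2_{\bar g_t}(x)
\]
span a dense subspace of $C([0,T])$. They do not depend on~$x_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a smooth, odd, nondecreasing function that vanishes on $[-1,1]$ and is a positive constant on $[2,\infty)$. The functional
\[
\int_{\TT^2}\Big(\frac12|\nabla\psi|^2-\int_0^\psi f\Big)\,dx_1\,dx_2
\]
is coercive on the space of $H^1$ functions that are odd in each variable, and it attains its minimum there. After multiplying~$f$ by a large constant, the minimum is negative, so a minimizer~$\psi$ is not zero. Replacing $\psi$ by~$|\psi|$ on $(0,\pi)^2$, we can assume that it is nonnegative on this square. It solves $-\Delta\psi=f(\psi)$ on~$\TT^2$, so it is smooth, and $U$ is a steady Euler flow with $\Omega=f(\psi)$. By the maximum principle and Hopf's lemma, $\psi>0$ in the square and $U_1(x_1,0)=\pd_2\psi(x_1,0)>0$ for $0<x_1<\pi$.

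To prove the second assertion, let $X:\RR\to(0,\pi)$ solve $\dot X=U_1(X,0)$ with $X(0)=\pi/2$, and set $E(t):=U_1(X(t),0)^2$. This function is positive and integrable, since $\int_\RR E\,dt=\int_0^\pi U_1(x_1,0)\,dx_1$. The flow of~$U$ preserves~$\psi$, so $|d\psi|^2_{\bar g_t}(x)$ is the value of~$|\nabla\psi|^2$ at the image of~$x$ at time~$t$. At $x=(X(\tau),0,x_3)$ we have $d\psi=E(\tau)^{1/2}dx_2$, and therefore
\[
E_x(t)=\frac{E(t+\tau)}{E(\tau)}\,.
\]
Suppose that a measure~$\mu$ on $[0,T]$ annihilates all these functions. Taking the Fourier transform in~$\tau$ of $\int E(t+\tau)\,d\mu(t)=0$ gives $\widehat E(k)\,\widehat\mu(-k)=0$. As $\widehat E$ is continuous and $\widehat E(0)>0$, the entire function~$\widehat\mu$ vanishes on an interval. Hence $\mu=0$, and the density follows from the Hahn--Banach theorem.
\end{proof}

We regard $\psi$ as a function on~$M$ and denote by~$\cO$ the connected component of $\{|\psi|<1\}$ that contains the plane $\{x_2=0\}$. For $\ep>0$ we set $U_\ep:=U$ if $M=\TT^3$, and
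\[
U_\ep:=\curl\big(\chi(\ep x)\,\psi\,e_3\big)\qquad\text{if }M=\RR^3\,,
\]
where $\chi\in C^\infty_c(\RR^3)$ equals~$1$ near the origin. We write $\si_U$ and $\si_{U_\ep}$ for the vorticity forms of these fields.

\begin{lemma}\label{L.weak}
Let $v$ be a smooth divergence-free field. For small~$\ep$, the Euler solution with datum $U_\ep+\ep v$ is smooth on $[0,T]$. As $\ep\to0$ it converges to~$U$ in $C([0,T],C^m_{\mathrm{loc}})$ for every~$m$.
\end{lemma}

\begin{proof}
On $\TT^3$ this is~\eqref{stab} with $\nu=0$. On~$\RR^3$, let $P_U$ be the pressure of~$U$ and let
\[
r_\ep:=(U_\ep\cdot\nabla)U_\ep+\nabla\big(\chi(\ep x)^2P_U\big)\,.
\]
This field is $O(\ep)$ in every~$C^m$ and is supported in a ball of radius $O(1/\ep)$, so $\|r_\ep\|_{W^{m,4}}\leq C\ep^{1/4}$. The difference $z:=u-U_\ep$ satisfies
\begin{gather*}
\pd_tz+(u\cdot\nabla)z+(z\cdot\nabla)U_\ep+r_\ep=-\nabla P_z\,,\\
-\Delta P_z=\pd_iz_j\,\pd_jz_i+\Div\big(2(z\cdot\nabla)U_\ep+r_\ep\big)\,,
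\end{gather*}
where $\pd_iz_j\,\pd_jz_i=\Div((z\cdot\nabla)z)$. Fix $m\geq3$ and let $h:=\|z\|_{W^{m,4}}$. The $C^{m+1}$ norm of~$U_\ep$ is bounded uniformly in~$\ep$, so the Calder\'on--Zygmund inequality gives $\|\nabla P_z\|_{W^{m,4}}\leq C(h^2+h+\ep^{1/4})$. The usual transport and commutator estimates then give $\dot h\leq C(h^2+h+\ep^{1/4})$. Since $h(0)=O(\ep)$, we get $h=O(\ep^{1/4})$ for $t\leq T$ as long as the solution exists. In particular the vorticity stays bounded, so the solution is smooth on $[0,T]$ by~\cite{BKM}.
\end{proof}

\begin{theorem}\label{T.control}
Let $\si_*$ be an exact 2-form on~$M$ with compact support. Let $\Theta^i$ be finitely many disjoint resonant tubes of~$\si_*$, of strength~$1$ and contained in~$\cO$. For each~$i$, let $G^i_t(y)$ be a smooth function on $[0,T]\times D$ that is invariant under the rotation of~$\Theta^i$. Given $m$ and $\eta>0$, there are a constant $\la>0$ and a diffeomorphism~$\Psi$, joined to the identity by an isotopy with compact support in~$\cO$, such that the following holds for all small $\ep>0$. The Euler solution with initial vorticity
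\begin{equation}\label{datum}
\si_0:=\si_{U_\ep}+\ep\,\Psi_*\si_*
\end{equation}
is smooth on $[0,T]$, the embeddings $\Psi\circ\Theta^i$ are resonant tubes of~$\si_0$ of strength~$\ep$, and their viscous Hamiltonians satisfy
\[
\sup_{0\leq t\leq T}\|\la^{-1}H^i_t-G^i_t\|_{C^m(D)}<\eta\,.
\]
\end{theorem}

\begin{proof}
We give the proof for one tube and omit the index~$i$. For several tubes one performs the construction on all of them simultaneously, with disjoint boxes and a common~$\la$. We extend~$\Theta$ to an embedding into~$\cO$ of the solid torus~$\cN'$ defined by a slightly larger disk~$D'$.

For any admissible~$\Psi$ and small~$\ep$, the form $\si_{U_\ep}$ vanishes on the image of $\Psi\circ\Theta$. Thus this is a resonant tube of~$\si_0$ of strength~$\ep$. The Euler solution is smooth on $[0,T]$ by Lemma~\ref{L.weak}. It remains to choose~$\Psi$.

\smallskip\noindent\emph{A formula for the Hamiltonian.}
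Given a metric~$g$ on~$\cN$, with components $g_{ij}$ in the coordinates $(y_1,y_2,s)$, consider the 1-form and the function
\[
a:=*_g(dy_1\wedge dy_2)\,,\qquad h[g]:=-\lan *_g\,da\ran\,.
\]
The components of~$a$ are $a_i=g_{3i}/\sqrt{\det g}$. Since $(*_gda)\wedge *_ga=a\wedge da$, the function that is averaged in~$h[g]$ is determined by
\begin{equation}\label{ada}
(*_gda)_3\;dy_1\wedge dy_2\wedge ds=a\wedge da\,.
\end{equation}
Let $g^\ep_t$ be the pullback of the Euclidean metric by $\phi_t\circ\Psi\circ\Theta$, where $\phi_t$ is the flow of the Euler solution. This map pulls the vorticity form at time~$t$ back to $\ep\,dy_1\wedge dy_2$. Hence it pulls $\om^\flat$ back to~$\ep a$ and $(\curl\om)^\flat$ back to~$\ep*da$, both computed with~$g^\ep_t$. This shows that
\[
H_t=\frac1t\int_0^th[g^\ep_\tau]\,d\tau\,.
\]
By Lemma~\ref{L.weak}, $g^\ep_t\to(\Psi\circ\Theta)^*\bar g_t$ smoothly as $\ep\to0$, uniformly in~$t$. Setting $Y_t:=\pd_t(t\,G_t)$, it therefore suffices to find $\Psi$ and~$\la$ such that
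\begin{equation}\label{goal}
\sup_{0\leq t\leq T}\big\|\la^{-1}h[(\Psi\circ\Theta)^*\bar g_t]-Y_t\big\|_{C^m(D)}<\tfrac34\eta\,.
\end{equation}

\smallskip\noindent\emph{Separation of variables.}
Using a partition of unity in~$t$, we can approximate~$Y$ in $C([0,T],C^m(D))$ by a finite sum of products of a continuous function of~$t$ and a smooth $R$-invariant function of~$y$. By Lemma~\ref{L.background}, each function of~$t$ can be approximated by a linear combination of the functions~$E_x$. Moreover, any smooth function~$c(y)$ is a difference of two smooth squares, namely $(\sqrt{c+C^2})^2-C^2$ with $C$ a large constant. We thus obtain finitely many points $x^j\in\{x_2=0\}$, signs $\iota_j=\pm1$ and smooth $R$-invariant functions~$A_j$ such that
\begin{equation}\label{approx1}
\sup_{0\leq t\leq T}\Big\|Y_t-\sum_j\iota_j\,A_j^2\,E_{x^j}(t)\Big\|_{C^m(D)}<\tfrac14\eta\,.
\end{equation}
By changing their third coordinates, we can assume that the points~$x^j$ are distinct. We extend each~$A_j$ to a smooth function supported in the interior of~$D'$.

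\smallskip\noindent\emph{Positioning the tube.}
Choose distinct numbers $s_j\in(0,1)$ and a small $r>0$, and let $S_j:=[s_j-r,s_j+r]$. The maps
\begin{equation}\label{boxes}
D'\times S_j\ni(y,s)\mapsto x^j+(ry_2,\ s-s_j,\ ry_1)
\end{equation}
are orientation-preserving embeddings with disjoint images in the connected open set~$\cO$. The same is true of the restrictions of~$\Theta$ to the boxes $D'\times S_j$. By the disk theorem~\cite[Section 8.3]{Hirsch}, there is a diffeomorphism~$\Psi_1$, joined to the identity by an isotopy with compact support in~$\cO$, such that $\Theta_1:=\Psi_1\circ\Theta$ is given by~\eqref{boxes} on each box.

Let $g_t:=\Theta_1^*\bar g_t$. On the boxes $ds$ corresponds to~$dx_2$, so the component $g_t^{33}$ of the inverse metric is the function $|dx_2|^2_{\bar g_t}$ evaluated at the point~\eqref{boxes}. Hence
\[
\|g_t^{33}(\cdot,s)-E_{x^j}(t)\|_{C^m(D)}\leq Cr\qquad\text{for } s\in S_j,\ t\in[0,T]\,,
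\]
with $C$ independent of~$r$. Take smooth functions $\chi_j(s)$, supported in the interior of~$S_j$, with $\int\chi_j^2\,ds=1$, and set
\[
\widetilde Y_t(y):=\sum_j\iota_j\,A_j(y)^2\;\frac1q\sum_{k=0}^{q-1}\int_{S_j}\chi_j(s)^2\,g_t^{33}(R^ky,s)\,ds\,.
\]
In view of~\eqref{approx1}, we can fix $r$ so small that
\begin{equation}\label{approx2}
\sup_{0\leq t\leq T}\|Y_t-\widetilde Y_t\|_{C^m(D)}<\tfrac12\eta\,.
\end{equation}

\smallskip\noindent\emph{Coiling the tube.}
Let $e_j(\theta):=(\cos\theta,\iota_j\sin\theta)$. Define $W_\la:\cN'\to\cN'$ to be the identity outside the boxes, and
\[
W_\la(y,s):=\big(y+\la^{-1}A_j(y)\,\chi_j(s)\,e_j(\la s),\ s\big)\qquad\text{on }D'\times S_j\,.
\]
For large~$\la$ this map is $C^1$-close to the identity on each slice $\{s=\text{const}\}$. It is therefore a diffeomorphism supported in the interior of~$\cN'$, and scaling the amplitudes down to zero joins it to the identity. We set $\Psi:=(\Theta_1\circ W_\la\circ\Theta_1^{-1})\circ\Psi_1$, where the first factor is extended by the identity. Then $(\Psi\circ\Theta)^*\bar g_t=W_\la^*g_t$. We claim that
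\begin{equation}\label{limit}
\la^{-1}h[W_\la^*g_t]\to\widetilde Y_t\qquad\text{in $C^m(D)$ as $\la\to\infty$, uniformly in~$t$.}
\end{equation}
Together with~\eqref{approx2}, this proves~\eqref{goal}.

The region outside the boxes contributes to $h[W_\la^*g_t]$ a term independent of~$\la$. On the $j$th box, the components of~$W_\la^*g_t$, and hence those of the associated form~$a$, are smooth functions of $(t,y,s,\theta,\la^{-1})$ up to $\la^{-1}=0$. They are $2\pi$-periodic in~$\theta$ and are evaluated at $\theta=\la s$. The only large terms in~\eqref{ada} appear when $\pd_s$ falls on~$\theta$, so
\begin{equation}\label{leading}
-\la^{-1}(*da)_3=\big(a_1\,\pd_\theta a_2-a_2\,\pd_\theta a_1\big)\big|_{\la^{-1}=0}+O(\la^{-1})\,.
\end{equation}
This estimate can be differentiated in~$y$, because the phase does not depend on~$y$.

At $\la^{-1}=0$, the differential of~$W_\la$ fixes $\pd_{y_1}$ and $\pd_{y_2}$ and sends $\pd_s$ to $\pd_s+v$, where $v:=A_j\chi_j\,e_j'(\theta)$. Its determinant is~$1$. Writing $g=g_t$, we then have
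\[
a_k=\frac{g_{3k}+g_{k1}v_1+g_{k2}v_2}{\sqrt{\det g}}\,,\qquad k=1,2\,.
\]
The terms of~\eqref{leading} that are linear in~$v$ have zero mean in~$\theta$. The quadratic term is
\[
\frac{g_{11}g_{22}-g_{12}^2}{\det g}\,(v_1\,\pd_\theta v_2-v_2\,\pd_\theta v_1)=\iota_j\,A_j^2\,\chi_j^2\,g^{33}\,.
\]
We now integrate in~$s$ as in~\eqref{average}. An integration by parts shows that the terms of zero mean contribute $O(\la^{-1})$ in~$C^m(D)$, while the quadratic terms add up to~$\widetilde Y_t$. This proves~\eqref{limit} and the theorem.
\end{proof}

\section{Creation and destruction of vortex tubes}\label{S.creation}

In this section $M=\TT^3$ and we prove Theorem~\ref{T1}. We construct a vorticity form with knotted resonant tubes and a weak Lyapunov function (Step~1), show that a drift across the tubes destroys all the contractible structures (Step~2), and choose the viscous Hamiltonians and the constants (Step~3).

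\subsubsection*{Step 1: Knotted resonant tubes with a Lyapunov function}

We begin with a coordinate adapted to the sign of~$\Omega$. On the compact set $\{|\psi|\geq1\}$, the function $\sin x_1\sin x_2$ has the sign of~$\psi$, and its absolute value is larger than some $c_1>0$. Let
\[
\zeta:=\sin x_1\sin x_2+c_1\cos x_1\cos x_2+i\sin(x_1-x_2)\,.
\]
A direct computation gives $\operatorname{Im}(\bar\zeta\,\pd_1\zeta)=c_1\cos^2x_2+\sin^2x_2>0$. For fixed~$x_2$, the point~$\zeta$ thus runs once around an ellipse centered at the origin. Hence $\xi:=\arg\zeta\in\TT$ is smooth, $\pd_1\xi>0$, and $(\xi,x_2,x_3)$ are global coordinates on~$\TT^3$. On $\{|\psi|\geq1\}$ the function $\cos\xi$ has the sign of~$\psi$, so there is $c_0\in(0,\frac12)$ such that
\begin{equation}\label{sign}
\Omega\cos\xi\geq0\,,\qquad \Omega=0\quad\text{on }\{|\cos\xi|\leq c_0\}\,.
\end{equation}
In these coordinates, the analog of the shear Beltrami field used in~\cite{ELP} is the exact form
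\[
\si_1:=d(\sin\xi\,dx_2-\cos\xi\,dx_3)=d\xi\wedge(\cos\xi\,dx_2+\sin\xi\,dx_3)\,.
\]
We identify 3-forms with functions by means of the volume form, so that $\al\wedge\si$ is the value of the 1-form~$\al$ on the vector field of~$\si$. Then
\begin{equation}\label{wedge}
dx_3\wedge\si_1=\cos\xi\;\pd_1\xi\,,\qquad dx_2\wedge\si_1=-\sin\xi\;\pd_1\xi\,,\qquad dx_3\wedge\si_U=\Omega\,.
\end{equation}

\begin{lemma}\label{L.model}
Let $L$ be a link contained in a ball. There are an exact 2-form~$\si_*$, a closed 1-form~$\al$ and disjoint resonant tubes $\Theta^i$ of~$\si_*$ in~$\cO$, with $q=1$ and strength~$1$, whose cores form a link isotopic to~$L$, such that:
\begin{enumerate}
\item $\si_*=\si_1$ on $\{|\cos\xi|\leq\frac12\}$, and $dx_3\wedge\si_*<0$ on $\{\cos\xi<0\}$.
\item $\al=dx_3$ outside~$\cO$, and $(\Theta^i)^*\al=\kappa\,dy_1$ for a constant $\kappa>0$.
\item On $\{\cos\xi>0\}$ we have $\al\wedge\si_*\geq0$, with equality only on the tubes and at finitely many other points of~$\cO$.
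\item Around each of these points there are positively oriented coordinates~$z$ in which $\al=dQ$ and $\si_*=*\,dQ$, where $Q=\pm(z_1^2+z_2^2-2z_3^2)$ and $*$ is the Euclidean Hodge operator in~$z$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $(x_1,x_2)=(0,0)$ we have $\psi=0$ and $\cos\xi=1$. We can thus take a thin solid cylinder $\cC:=\{x_1^2+x_2^2\leq r_0^2\}$ contained in $\cO\cap\{\cos\xi>\frac12\}$. Let $B:=\cC\cap\{|x_3|\leq1\}$.

Draw a diagram of~$L$ on the disk $B\cap\{x_3=0\}$. At each crossing attach a small unknotted handle to the disk, and let the upper strand run along the handle and the lower strand pass under it. This places~$L$, up to isotopy, on a disk with unknotted handles. Such a handle is exactly what a level surface acquires when one creates, in a small ball, a cancelling pair of critical points of indices 1 and~2 with critical values on either side of the level (see~\cite[Lemma 8.2]{Milnor}). Hence there is a Morse function~$F$ on~$B$, equal to~$x_3$ near~$\pd B$ and with critical points of indices 1 and~2 only, whose regular level $\{F=0\}$ contains~$L$. We set $\al:=dF$ in~$B$ and $\al:=dx_3$ elsewhere.

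By the Morse lemma, $\al=dQ$ in suitable positively oriented coordinates around each critical point. As $Q$ is harmonic, $*\,dQ$ is closed. Cutting off a local primitive of $*\,dQ-\si_1$, we obtain an exact form~$\si_2$ that equals $*\,dQ$ near each critical point and $\si_1$ outside small balls in the interior of~$B$. Then $\al\wedge\si_2>0$ in punctured neighborhoods of the critical points, and also in~$\cC$ outside a compact subset of the interior of~$B$. Therefore the set~$\cK$ of noncritical points of~$\cC$ where $\al\wedge\si_2\leq0$ is a compact subset of the interior of~$B$.

We correct the sign on~$\cK$ following Calabi~\cite{Calabi}. The stable and unstable manifolds of~$\nabla F$ have dimension at most~2, so a dense set of points of~$B$ lie on gradient lines that go from the bottom of~$B$ to its top. Given $x\in\cK$, we deform one of these lines in a flow box so that it passes through~$x$ and $F$ still increases along it. We then close it up in $\cC\setminus B$ with an arc on which $x_3$ increases. This gives an embedded loop through~$x$, in the interior of~$\cC$, on which $\al$ is positive. A thin neighborhood of this loop is a product of a disk, with coordinates $(z_1',z_2')$, and a circle, and $\al$ is positive on all the circles. Let $\si_x:=\chi(z')\,dz_1'\wedge dz_2'$, where $\chi\geq0$ is a bump function. With the right orientation of the disk, $\si_x$ is a closed form that vanishes near the critical points and satisfies $\al\wedge\si_x\geq0$, with strict inequality at~$x$. Its cohomology class is a positive multiple of that of $dx_1\wedge dx_2$, because the loop is homotopic to the vertical circle.

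By compactness, there is a finite combination~$\si'$ of the forms~$\si_x$, with positive coefficients, such that $\al\wedge(\si_2+\si')>0$ on~$\cK$. Let $\chi_0(x_1,x_2)\geq0$ be a bump function supported near $(\pi,0)$, in the region $\{\cos\xi<-\frac12\}$. We normalize it so that
\[
\si_3:=\si_2+\si'-\chi_0\,dx_1\wedge dx_2
\]
is exact. This form satisfies the first and last assertions, and $\al\wedge\si_3>0$ on $\{\cos\xi>0\}$ except at the critical points of~$F$.

It remains to insert the tubes. The form~$\si_3$ restricts to an area form on $\{F=0\}$. On an annulus around a component of~$L$ in this surface we can therefore write it as $\kappa\,dy_2\wedge ds$, where $s\in\RR/\ZZ$, the component is $\{y_2=0\}$, and $\kappa>0$ is any given constant. We extend $y_2$ and~$s$ as constants along the vortex lines of~$\si_3$ and set $y_1:=F/\kappa$. For small~$\kappa$ this gives positively oriented coordinates on disjoint neighborhoods $\{|y|\leq3\}$ of the components, in which
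\[
\al=\kappa\,dy_1\,,\qquad \si_3=\kappa\,dy_2\wedge ds\,.
\]
Take a smooth nondecreasing function~$\rho$ on $[0,\infty)$ that vanishes exactly on $[0,1]$ and equals~$1$ on $[2,\infty)$. We define $\si_*:=\si_3$ outside these neighborhoods, and
\[
\si_*:=\kappa\,d\big(y_2\,\rho(|y|)\big)\wedge ds+\big(1-\rho(|y|)\big)\,dy_1\wedge dy_2
\]
inside them. The difference $\si_*-\si_3$ is closed and supported in the ball~$B$, so $\si_*$ is exact. The sets $\{|y|\leq1\}$ are resonant tubes of strength~1. Finally,
\[
\al\wedge\si_*=\kappa^2\Big(\rho(|y|)+\frac{y_2^2}{|y|}\,\rho'(|y|)\Big)\,dy_1\wedge dy_2\wedge ds
\]
vanishes for $|y|\leq1$ and is positive for $|y|>1$.
\end{proof}

\subsubsection*{Step 2: Absence of contractible vortex structures}

\begin{lemma}\label{L.absence}
Let $\si_*$ and $\Theta^i$ be as in Lemma~\ref{L.model}, and fix $\ep>0$. There is an integer~$m_1$ with the following property. Let $\be$ be a smooth 1-form on~$\TT^3$ such that
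\begin{equation}\label{drift}
\pd_2\lan(\Theta^i)^*\be\ran>0\quad\text{on $D$, for all $i$.}
\end{equation}
Then there are a $C^{m_1}$ neighborhood of~$\be$ and $\ga_0>0$ such that, for all smooth $\be'$ in this neighborhood and $0<\ga<\ga_0$, the form
\[
\si:=\si_U+\ep\,\si_*+\ga\,d\be'
\]
has no contractible closed vortex lines and no contractible vortex tubes.
\end{lemma}

\begin{proof}
Write $\bar\si:=\si_U+\ep\si_*$. On $\{|\cos\xi|\leq c_0\}$ we have $\bar\si=\ep\si_1$, and the return map of this form to $\{x_2=0\}$ is the twist map
\[
(x_3,\xi)\mapsto(x_3-2\pi\cot\xi,\ \xi)\,.
\]
The return map of~$\si$ is $O(\ga)$-close to it in~$C^{m_1-1}$, and has the intersection property because $\si$ is exact. If $m_1$ is large and $\ga$ is small, Theorem~\ref{T.Moser} (with twist parameter equal to~1) gives an invariant torus of~$\si$ in each of the four components of $\{c_0/2<|\cos\xi|<c_0\}$, close to a level set of~$\xi$. These tori divide~$\TT^3$ into four closed invariant slabs.

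We claim that for each slab there is a closed 1-form~$\al'$ on~$\TT^3$ such that
\begin{equation}\label{lyap}
\al'\wedge\si>0\quad\text{on the slab, except at finitely many zeros of~$\si$.}
\end{equation}
This implies the lemma. Indeed, a closed vortex line lies in one slab, and the integral of~$\al'$ along it is positive, so it is not contractible. On a contractible vortex tube~$V$ each form~$\al'$ would be exact, and $V$ would meet some slab in a compact invariant set of positive volume. On this set a primitive of~$\al'$ would increase strictly along all nonconstant vortex lines, in contradiction with the Poincar\'e recurrence theorem.

Two of the slabs lie in $\{|\cos\xi|\leq c_0\}$, and for them we can take $\al'=\pm dx_2$ by~\eqref{wedge}. A third one lies in $\{\cos\xi\leq-c_0/2\}$, where $\al'=-dx_3$ works by~\eqref{sign} and Lemma~\ref{L.model}. The last slab lies in the compact set $S:=\{\cos\xi\geq c_0/2\}$. On~$S$ we have $\al\wedge\bar\si\geq0$, with equality only on the tubes and at the critical points of~$F$. We will take
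\[
\al':=\al+\ga\,dk_1+\ga\,dk_2\,,
\]
where $k_1$ is supported near the tubes and $k_2$ near the critical points, the two supports being disjoint.

On each tube, $\bar\si=\ep\,dy_1\wedge dy_2$ and $\al=\kappa\,dy_1$, so
\[
\al\wedge d\be+dk_1\wedge\bar\si=\big[\kappa\,(\pd_2\be_3-\pd_s\be_2)+\ep\,\pd_sk_1\big]\,dy_1\wedge dy_2\wedge ds\,.
\]
The mean in~$s$ of $\pd_2\be_3-\pd_s\be_2$ is $\pd_2\lan\be\ran$. Integrating in~$s$, we find a smooth function~$k_1$ on the tube for which the bracket equals $\kappa\,\pd_2\lan\be\ran$, and we extend it smoothly. By~\eqref{drift}, there are a neighborhood of the tubes and $c>0$ such that $\al\wedge d\be'+dk_1\wedge\bar\si\geq c$ there for all $\be'$ close to~$\be$. In this neighborhood, for small~$\ga$,
\[
\al'\wedge\si=\al\wedge\bar\si+\ga\,(\al\wedge d\be'+dk_1\wedge\bar\si)+O(\ga^2)\geq c\ga-C\ga^2>0\,.
\]

Near a critical point, write $\si=i_Z(dz_1\wedge dz_2\wedge dz_3)$. Then $Z=\ep\nabla Q+O(\ga)$ in~$C^1$. Since $\nabla Q$ is an invertible linear map, $Z$ has a zero $z_*=O(\ga)$, and
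\[
Z(z)=\ep\,\nabla Q(z-z_*)+O(\ga\,|z-z_*|)\,.
\]
Let $k_2$ be the product of $\ga^{-1}[Q(z-z_*)-Q(z)]$ and a fixed cutoff that equals~1 on a small ball centered at the critical point. This function is bounded in~$C^1$ uniformly in~$\ga$. On the ball we have $\al'=d\,[Q(z-z_*)]$, so $\al'(Z)\geq c\,|z-z_*|^2$ for small~$\ga$.

On the rest of~$S$, the function $\al\wedge\bar\si$ is bounded below by a positive constant, and $\al'\wedge\si=\al\wedge\bar\si+O(\ga)$. This proves~\eqref{lyap}.
\end{proof}

\subsubsection*{Step 3: Choice of the Hamiltonians and end of the proof}

Let $L$ be the union of copies of $L_1,\dots,L_n$ placed in disjoint balls, and let $\si_*$ and~$\Theta^i$ be given by Lemma~\ref{L.model}. For each~$k$, take a smooth function $b_k(t)$ that equals~1 on~$I_k$ and 0 on~$J$. If the core of~$\Theta^i$ is a component of~$L_k$, we set
\[
G^i_t(y):=b_k(t)\,|y|^4+\big(1-b_k(t)\big)\,y_2\,.
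\]
The circle $\Gamma:=\{|y|=\frac12\}$ is a twisting curve of~$|y|^4$. Let $m\geq1$ and $\eta<1$ be the constants that Lemma~\ref{L.tubes} associates with this curve and a small~$\de$. We apply Theorem~\ref{T.control} with $m$ and~$\eta/2$ to obtain $\la$ and~$\Psi$, and we fix an admissible~$\ep$. Let $u_0$ be the divergence-free field of zero mean with vorticity~\eqref{datum}. None of these choices involves the viscosity.

Let $m':=\max\{m+1,m_1\}$ and $m_0:=m'+4$. Suppose that $t\in(0,T]$, $0<\nu\leq\nu_0$ and $\|w\|_{H^{m_0}}\leq c\nu t$, where $\nu_0$ and~$c$ are small. The solution with datum $u_0+w$ is smooth on $[0,T]$ by~\eqref{stab}. Since $\Psi$ is supported in~$\cO$, where $\si_U$ vanishes, Lemma~\ref{L.pullback} gives
\begin{equation}\label{conj}
(\phi^\nu_t\circ\Psi)^*\si^\nu_t=\si_U+\ep\,\si_*+\nu t\,d\be'\,,\qquad \|\be'-\Psi^*\be_t\|_{C^{m'}}\leq C\,(\nu_0+c)\,,
\end{equation}
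with $\be':=\Psi^*\big(\be^\nu_t+w^\flat/(\nu t)\big)$. The diffeomorphism $\phi^\nu_t\circ\Psi$ is isotopic to the identity, so it suffices to study the right hand side of this identity.

If $t\in J$, then $G^i_t=y_2$ for all~$i$, and hence $\pd_2H^i_t\geq\la/2$. Thus $\Psi^*\be_t$ satisfies~\eqref{drift}. The set $\{\Psi^*\be_t:t\in J\}$ is compact in~$C^{m_1}$, so it is covered by finitely many of the open neighborhoods given by Lemma~\ref{L.absence}. If $\nu_0$ and~$c$ are small, that lemma applies to~\eqref{conj} with $\ga=\nu t$ for all $t\in J$. Therefore there are no contractible closed vortex lines or vortex tubes at these times.

If $t\in I_k$ and $\Theta^i$ corresponds to a component of~$L_k$, the pullback of~\eqref{conj} by~$\Theta^i$ is
\begin{equation}\label{intube}
\ep\,(dy_1\wedge dy_2+\ga\,d\be'')\,,\qquad \ga:=\la\nu t\,,\qquad \be'':=(\la\ep)^{-1}(\Theta^i)^*\be'\,.
\end{equation}
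The form~$\be''$ is bounded in~$C^{m+1}$ uniformly in $\nu$, $t$ and~$w$, and
\[
\big\|\lan\be''\ran-|y|^4\big\|_{C^m(D)}\leq\tfrac12\eta+C\,(\nu_0+c)<\eta\,.
\]
For small~$\nu_0$, Lemma~\ref{L.tubes} yields a vortex tube close to $\{|y|\leq\frac12\}$. The images of these tubes by $\phi^\nu_t\circ\Psi\circ\Theta^i$ are vortex tubes of the fluid whose cores form a link isotopic to~$L_k$. Their circulations are close to $\pi\ep/4$. As $\phi^\nu_t$ preserves volume, their volumes are at least those of the fixed sets $\Psi\circ\Theta^i(\{|y|\leq\frac14\})$. If $0\in I_k$, at time~$0$ we simply take the resonant tubes themselves. After decreasing~$c$, Theorem~\ref{T1} follows.

\section{Untying a vortex knot}\label{S.untying}

In this section we prove Theorem~\ref{T2}. The map $(y,s)\mapsto(e^{2\pi ips/q}y,s)$ identifies~$\cN$ with the standard solid torus $D\times\RR/\ZZ$, and sends the curves $\{y=\text{const}\neq0\}$ to curves that wind $q$~times along the core and $p$~times around it. Hence, for suitable $p$ and~$q$, there is an orientation-preserving embedding~$\Theta$ of a slightly larger solid torus~$\cN'$ into a ball of~$\cO$ whose core is isotopic to~$K$, and which maps these curves to knots isotopic to~$K'$. Let $\si_*:=\Theta_*(\chi(|y|)\,dy_1\wedge dy_2)$, extended by zero, where the cutoff~$\chi$ equals~1 on $[0,1]$ and vanishes near~$\pd\cN'$. This form is closed and supported in a ball, so it is exact, and $\Theta$ is a resonant tube of it.

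Let $D_0:=\{|y|\leq\frac12\}$. In the open sector $\{0<\arg y<2\pi/q,\ 0<|y|<1\}$ we choose disjoint smooth Jordan curves $\Gamma'_1,\dots,\Gamma'_\ell$, each enclosing the previous one, such that:
\begin{enumerate}
\item $\Gamma'_{\ell-1}$ lies in the interior of~$D_0$ and encloses an area larger than $(1-\frac\de2)|D_0|/q$.
\item $\Gamma'_\ell$ is not contained in~$D_0$.
\item The disk bounded by~$\Gamma'_1$, and the annuli between $\Gamma'_j$ and~$\Gamma'_{j+1}$ for $j\leq\ell-2$, have area less than $\frac\de2|D_0|/q$.
\end{enumerate}
There is a smooth $R$-invariant function~$G'$ for which all of them are twisting curves. To see this, foliate a thin neighborhood of each curve by Jordan curves, let $G'$ be the square of the area enclosed by the leaf, and extend it $R$-invariantly. The frequency is then proportional to the area, so its derivative does not vanish. We also choose circles $\Gamma_j$ centered at the origin that satisfy the same three conditions with $q$ replaced by~$1$. They are twisting curves of $G:=|y|^4$.

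We apply Theorem~\ref{T.control} to the function $b(t)\,G+(1-b(t))\,G'$, where $b$ is smooth and equals~1 on~$I$ and 0 on~$I'$. As in Step~3 above, we take $m$ and~$\eta$ so that Lemma~\ref{L.tubes} applies to all these curves with a very small error, and then we fix~$\ep$. This defines~$u_0$. We set
\[
N:=\Psi\circ\Theta(\{|y|\leq\tfrac12\})\,,\qquad \Sigma:=\Psi\circ\Theta(D_0\times\{0\})\,.
\]
By Lemma~\ref{L.pullback}, the pullback of the vorticity by $\phi^\nu_t\circ\Psi\circ\Theta$ has the form~\eqref{intube}. In particular, the flux form on~$\Sigma_t$ is $\ep(1+O(\nu))\,dy_1\wedge dy_2$. The flux through~$\Sigma_t$ thus tends to~$\pi\ep/4$, and shares agree with normalized areas in~$D_0$ up to an error~$O(\nu)$.

Let $t\in I'$ and let $\nu$ be small. Lemma~\ref{L.tubes} gives nested vortex tubes $V_1\subset\dots\subset V_\ell$ of type~$K'$, and every vortex line on~$\pd V_j$ is dense in~$\pd V_j$. Each~$V_j$ meets the section $\{s=0\}$ in $q$ disks, whose boundaries are close to the curves~$R^k\Gamma'_j$. Hence $V_{\ell-1}$ is contained in~$N_t$ and has share larger than $1-\de$, while $\pd V_\ell$ is not contained in~$N_t$. Moreover, each of the sets $V_1$, $V_{j+1}\setminus V_j$ and $M\setminus V_\ell$ carries a fraction less than~$\de$ of the flux through~$\Sigma_t$.

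It remains to show that any vortex tube $V\subset N_t$ with share at least~$\de$ is of type~$K'$. If $V$ met~$\pd V_\ell$, it would contain the closure of a vortex line on this torus, and so the whole torus. This is impossible because $\pd V_\ell\not\subset N_t$. As $V$ is connected and its share is too large for it to lie in $M\setminus V_\ell$, it lies in the interior of~$V_\ell$. Likewise, if the invariant set~$\pd V$ meets some~$\pd V_j$, then it contains~$\pd V_j$. In that case the two tori coincide, so $V=V_j$ and we are done.

Otherwise, $\pd V$ lies in the interior of~$V_1$ or of one of the shells $V_{j+1}\setminus V_j$. The region outside~$V_1$ (respectively, outside~$V_{j+1}$) is connected, misses~$\pd V$ and is not contained in~$V$, so it is disjoint from~$V$. The share of~$V$ then excludes the first possibility, and in the second it forces~$V$ to meet~$V_j$. Since $V_j$ is connected and misses~$\pd V$, we get $V_j\subset V\subset V_{j+1}$. The torus~$\pd V$ thus separates the two ends of the shell, which is diffeomorphic to $\TT^2\times[0,1]$. Its projection to~$\TT^2$ then has degree~$\pm1$, so it induces an isomorphism of fundamental groups. Hence $\pd V$ is incompressible in the shell. A closed connected incompressible surface in $\TT^2\times[0,1]$ is isotopic to $\TT^2\times\{\frac12\}$ by~\cite[Section 3]{Waldhausen}, so $V$ is isotopic to~$V_j$.

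For $t\in I$ the same argument applies to the circles~$\Gamma_j$, which give tubes of type~$K$. This proves Theorem~\ref{T2}.

\begin{remark}
The same construction makes tubes merge and split. Take $q=1$, and prescribe three successive families of twisting curves: two curves that almost bound the left and right halves of~$D$, then one circle close to~$\pd D$, and then two curves that almost bound the upper and lower halves. Two parallel tubes of any knot type then give way to a single one, and later to two new tubes. Each new tube takes about half of its flux from each of the old ones.
\end{remark}

\section{Conclusions}\label{S.conclusions}

We close with some comments on what these results do and do not say.

Reconnection is understood here, as in~\cite{ELP}, as a change in the topology of the vortex lines and tubes. Our solutions converge smoothly to an Euler flow, and Kelvin's theorem holds for them up to an error~$O(\nu)$ on any fixed material loop. What changes by an amount of order one is the way in which the flux is organized into tubes. A vortex line needs a number of turns of order $1/(\nu t)$ to cross a resonant tube, so the effect concerns long vortex lines. We do not claim that this is the mechanism at work in the violent collisions seen in experiments, and we do not obtain an order-one violation of Kelvin's theorem. For a fixed smooth datum and a fixed time, such a violation would require a singularity of the Euler solution. Note also that the constant~$c$ in Theorem~\ref{T1} is small, and that we only prove smoothness on the arbitrarily long, but prescribed, interval $[0,T]$.

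As long as the Euler solution is smooth, some degeneracy of the datum cannot be avoided. By~\eqref{pullback} and KAM theory, an initial tube bounded by a Diophantine torus with nonzero twist persists on $[0,T]$ for all small~$\nu$. There is also an obstruction to the creation of tubes. Suppose that, along a sequence $\nu\to0$, the solutions have contractible tubes of volume at least~$c$ at some times in $[0,T]$, and that the lifts of these tubes to~$\RR^3$ have bounded diameter. Pull them back by the fluid flow and pass to a Hausdorff limit. By~\eqref{pullback}, the limit is a compact subset of~$\RR^3$, of volume at least~$c$, that is invariant under the initial vorticity. This is why the time~$0$ is excluded from~$J$. If one restarts our solutions at a time in~$J$, one obtains data without contractible structures, which depend on~$\nu$ but converge in~$C^\infty$.

The radius of stability in Theorem~\ref{T1} has the optimal order in~$\nu$ for our datum. Indeed, take $w$ so that $w^\flat=C\nu t\,y_2\,ds$ on the resonant tubes, up to an exact form, with $C$ a large constant. Then $w=O(\nu t)$ in every norm and~\eqref{drift} holds, so by Lemma~\ref{L.absence} there are no contractible tubes at time~$t$.

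Finally, the proofs use only two properties of the equations: the estimate~\eqref{stab}, and the fact that a closed 2-form is transported and diffused by a flow close to~$U$. Both hold for the magnetic field in incompressible magnetohydrodynamics on~$\TT^3$, with initial velocity~$U$ and initial magnetic field~$\ep\Psi_*\si_*$. The resistivity replaces~$\nu$ as the coefficient of $t\,d\be^\nu_t$ in~\eqref{pullback}, and the term~$\si_U$ is simply omitted in Lemma~\ref{L.absence}. Theorems~\ref{T1} and~\ref{T2} therefore carry over to magnetic flux tubes on~$\TT^3$, with reconnection times that depend neither on the resistivity nor on the viscosity, provided that both are small.

\end{document}
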